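\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\tL{\widetilde{\mathcal L}}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\cI{\mathcal I}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cE{\mathcal E}
\def\La{\Lambda}
\def\les{\lesssim}
\def\p{\partial}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\sgn{\operatorname{sgn}}
\def\uas{u_{\rm as}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{The cubic NLS on the line with an inverse power potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For potentials that behave like $c_\pm|x|^{-\rho}$, $0<\rho\le2$, we determine exactly when small localized solutions of the cubic NLS on the line decay at the free rate, and we prove modified scattering whenever they do. This covers Coulomb and slower tails, inverse square couplings down to the Hardy constant, and non-generic short-range potentials without symmetry. The proof twists the Galilei field by a Darboux transform.
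\end{abstract}

\tableofcontents

\section{Introduction}

We study small solutions of
\begin{equation}\label{nls}
i\p_tu=\cL u+\mu|u|^2u,\qquad \cL=-\p_x^2+V,\qquad u(0)=u_0,\quad\mu=\pm1,
\end{equation}
on the line, with a real potential $V$ that may decay very slowly. Our main result is the following.

\begin{thm}\label{main}
Let $0<\rho\le2$ and $c_\pm\in\R$, with $c_+c_-\neq0$ if $\rho<2$. Suppose that
\[
V=c_\pm\jap x^{-\rho}+V_*\quad\text{for }\pm x>0,\qquad \jap x^\gamma V_*\in L^1(\R)\quad\text{for some }\gamma>1 .
\]
Then the following are equivalent.
\begin{itemize}
\item[(i)] $\cL\ge0$, and no nonzero solution of $\cL\varphi=0$ tends to zero at both ends of the line.
\item[(ii)] There are $\eps_0,C>0$ such that $\|\jap xu_0\|_{L^2}\le\eps\le\eps_0$ implies $\|u(t)\|_{L^\infty}\le C\eps t^{-1/2}$ for all $t>0$.
\end{itemize}
When they hold, small solutions exhibit modified scattering: $\|u-\uas\|_{L^2}$ decays like a power of $t$, with $\uas$ given by \eqref{uas} for a unique $u_\infty\in L^2\cap L^\infty$. For $\rho=2$,
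\[
\uas=(2t)^{-\frac12}\exp\Big(i\frac{x^2}{4t}-\frac{i\mu}2\Big|u_\infty\Big(\frac x{2t}\Big)\Big|^2\log t\Big)u_\infty\Big(\frac x{2t}\Big).
\]
If $\cL\ge0$ and $\cL\varphi=0$ has no nonzero bounded solution, then decay and modified scattering hold also for $\gamma=1$ and for data that are small in $\jap x^{-s}L^2$, for any $s>\frac12$. In this case $t^{1/2}\|u-\uas\|_{L^\infty}$ decays like a power of $t$ as well.
\end{thm}

Theorems~\ref{thmAB} and~\ref{thmC} give the rates, and the former allows more general potentials. Condition (i) holds for all $V\ge0$. The theorem fails for every $\gamma<1$ and every $s\le\frac12$, see Proposition~\ref{sharp}. Two restrictions remain. The exponent $\rho$ is the same at both ends. Also, when there is a bounded zero energy solution we treat only $s\ge1$, and we do not obtain asymptotics in $L^\infty$.

The closest earlier result is due to Krieger, Schlag and Widmayer~\cite{KSW}. They treat $V=2/(1+x^2)$ with weighted $H^1$ data, and obtain remainders $t^{-3/5}$ in $L^\infty$ and $t^{-1/5}$ in $L^2$. They also remark that their method extends to positive inverse square tails. For their potential we need no derivative of the data, and we obtain $t^{-3/4+}$ and $t^{-1/2+}$. (Their equation is the complex conjugate of \eqref{nls}, with $\mu$ reversed.)

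For $V=0$, modified scattering goes back to Ozawa~\cite{Oz} and Hayashi--Naumkin~\cite{HN}; see also \cite{KP,IT}. Generic potentials with $\jap x^\gamma V\in L^1$ were handled by Naumkin~\cite{Nau}, Germain--Pusateri--Rousset~\cite{GPR}, Chen--Pusateri~\cite{CP1} ($\gamma>\frac52$) and Stewart~\cite{St} ($\gamma>2$). For non-generic potentials, Chen--Pusateri~\cite{CP2} need a symmetry of the resonance. Without symmetry, Polneau~\cite{Pol} reached times $\exp(c\eps^{-2})$ for $\gamma>\frac52$. The case $c_\pm=0$ of Theorem~\ref{main} gives $\gamma=1$ for generic potentials, and all times for non-generic ones. For long-range potentials, Kawamoto--Mizutani~\cite{KM} solved the final state problem when $\rho>\frac12$. We know of no earlier result on the initial value problem with $\rho<2$.

Our argument does not use the distorted Fourier transform. We factor $\cL=A^*A$ through a positive zero energy solution and put $A$ in place of $\p_x$ in the Galilei field. The resulting field is a first order differential operator, so it obeys a product rule, and it almost intertwines $\cL$ with $AA^*$. Its norm is the one introduced by Cuccagna--Georgiev--Visciglia~\cite{CGV} when $\rho=2$. Darboux transforms were used for other dispersive problems in \cite{KMM,LS}. From \cite{St,KSW} we take the strategy of combining a Galilei field, improved local decay, and the wave packets of Ifrim--Tataru~\cite{IT} in an outer region. For $\rho<2$ we use a Hamilton--Jacobi phase, as in linear long-range scattering and in~\cite{KM}. For an asymmetric resonance a different mechanism appears: the zero frequency amplitude is \emph{damped} at fifth order, for either sign of $\mu$.

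Section~\ref{s2} contains the spectral estimates. Section~\ref{s3} constructs the field and proves the main linear bound, and Section~\ref{s4} passes to fractional norms adapted to the cubic term. Sections~\ref{s5} and~\ref{s6} derive the asymptotics. Section~\ref{s7} treats bounded resonances, and Section~\ref{s8} proves necessity and sharpness.

\smallskip\noindent\emph{Notation.}
We write $\|\cdot\|$ for the $L^2(\R)$ norm and $\cN(u)=|u|^2u$. The cutoff $\chi$ is smooth and even, takes values in $[0,1]$, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. The bump $\eta\in C_c^\infty(-1,1)$ has integral one. The letter $g$ denotes a nonnegative integrable function that may change from line to line. For potentials in $L^1+L^\infty$ the Strichartz estimates hold locally in time~\cite{Yaj}. Hence \eqref{nls} has a unique global solution in $C_tL^2\cap L^4_{\rm loc}L^\infty$ for every $u_0\in L^2$, by the contraction argument of~\cite{Ts}. This is the solution we mean.

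\section{The spectral theory of $\cL$}\label{s2}

\subsection{Zero energy solutions and factorization}

Put $N=2/\rho$ and $m=\jap x^{-\rho/2}$. Throughout,
\begin{equation}\label{V1}
V=V_0+V_1,\qquad \jap x|V_1|\les\jap x^{-1}+g ,
\end{equation}
and we are in one of three settings.
\begin{itemize}
\item[(A)] $\rho=2$, $V_0=0$, $\cL\ge0$, and for some $\sigma_0\in(\frac12,1]$,
\begin{equation}\label{H}
\|m^{\sigma_0}f\|\les\|f\|^{1-\sigma_0}\|\cL^{1/2}f\|^{\sigma_0},\qquad f\in H^1 .
\end{equation}
\item[(B)] $0<\rho<2$, $|\p_x^jV_0|\les_j\jap x^{-\rho-j}$ for all $j\ge0$, $-xV_0'\gtrsim|x|^{-\rho}$ for large $|x|$, and $\cL$ has no eigenvalue in $(-\infty,0]$. Here we set $\sigma_0=1$.
\item[(C)] $V$ is as in Theorem~\ref{main} with $\rho=2$, $V_0=0$, and $\cL\varphi=0$ has a bounded positive solution $\varphi$ that does not tend to zero at both ends.
\end{itemize}
By Hardy's inequality, (A) holds with $\sigma_0=1$ for every nonzero $V=V_1\ge0$ satisfying \eqref{V1}.

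In each case $\cL\ge0$, so by Sturm's theory $\cL\varphi=0$ has a positive solution. Let
\[
q=\varphi'/\varphi,\qquad A=\p_x-q,\qquad \cL=A^*A,\qquad \tL=AA^*=\cL-2q' .
\]
Then $q'+q^2=V$. The operator $A$ intertwines $\cL$ and $\tL$, and by polar decomposition it maps each spectral subspace of $\cL$ over a compact subset of $(0,\infty)$ onto that of $\tL$. Write $P_\La=\one_{[0,\La^2]}(\cL)$. In case (B), let $q_0$ be smooth and equal to $\sgn(x)\sqrt{V_0}$ for large $|x|$. Otherwise let $q_0=0$.

We use one fact about Riccati equations. If $\beta$ solves
\begin{equation}\label{ric}
\dot\beta=c-\beta^2+o(1)(1+|\beta|)+e,\qquad e\in L^1,
\end{equation}
on a half-line $[s_0,\infty)$, then $\beta$ converges to a root of $\beta^2=c$. Indeed, $\beta+\int_s^\infty e$ solves the same type of equation with $e=0$. For large $s$ it can cross a level that is not a root in only one direction, so it has a limit in $[-\infty,\infty]$. The equation excludes $+\infty$ and finite limits that are not roots, while $-\infty$ would force blowup.

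\begin{lem}\label{qlem}
One can choose $\varphi$ so that $q_1=q-q_0$ satisfies $|q_1|\les\jap x^{-1}$ and $|(xq_1)'|\les\jap x^{-1}+g$. If $\rho=2$, every positive solution has this property.
\end{lem}
\begin{proof}
Let $\rho=2$, and let $\phi$ be a cutoff to $\jap x\simeq D$. Integrating $q'+q^2=V$ against $\phi^2$ gives $\int\phi^2q^2\les D^{-1}$, and then $\int\phi^2|q'|\les D^{-1}$. Thus $|q|\les\jap x^{-1}$, and $(xq)'=q+xV-xq^2$ gives the second bound.

In case (B), $\beta=q/q_0$ solves \eqref{ric} with $c=1$ in the variable $\int^xq_0$. So at each end $q/q_0\to\pm1$, and $\varphi$ grows or decays faster than any power. It cannot decay at both ends. If it decays only at $+\infty$, say, we replace it by $\varphi(1+\int_{-\infty}^x\varphi^{-2})$. Hence we may assume that $q/q_0\to1$ at both ends. For large $x>0$ put $q_*=q_0-q_0'/(2q_0)$ and $d=q-q_*$. Then
\[
d'+(q+q_*)d=e_1+e_2,\qquad q+q_*\simeq m,\qquad |e_1|\les x^{-2},\qquad xe_2\in L^1 .
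\]
Split $d=d_1+d_2$ accordingly. We have $m|d_1|\les x^{-2}$. Since $xm\to\infty$, we also have $(x|d_2|)'\le-cxm|d_2|+x|e_2|$, so $xd_2\in L^\infty$ and $xmd_2\in L^1$. The claim follows from the equation for $d$. The other end is the same.
\end{proof}

The next lemma is a version of the low energy localization that is familiar for slowly decaying repulsive potentials~\cite{Yaf}.

\begin{lem}\label{weights}
In case {\rm(B)}, for every $k\ge0$,
\begin{equation}\label{hardy}
\|m^{k+1}f\|\les\|m^kAf\|,\qquad\|m^{k+1}Af\|\les\|m^k\cL f\| .
\end{equation}
In cases {\rm(A)} and {\rm(B)}, \eqref{H} holds, and
\begin{equation}\label{low}
\|\jap x^{-\sigma_0}P_\La\|\les\La^{N\sigma_0},\qquad\|m^{N-1}AP_\La\|\les\La^N .
\end{equation}
\end{lem}
\begin{proof}
In case (B), for $x\ge0$, and likewise for $x\le0$,
\[
f(x)=-\int_x^\infty\frac{\varphi(x)}{\varphi(y)}Af(y)\,dy,\qquad Af(x)=\frac c{\varphi(x)}-\int_0^x\frac{\varphi(y)}{\varphi(x)}\cL f(y)\,dy .
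\]
In the variable $\int_0^xm$ both kernels decay exponentially off the diagonal, while $m$ is a polynomial weight. Young's inequality gives \eqref{hardy}, with the constant $c$ controlled by the relation $\jap{Af,1/\varphi}=0$. Iterating, $\|m^kP_\La\|\les\La^k$ and $\|m^kAP_\La\|\les\La^{k+1}$ for integers $k$, hence for all $k\ge0$ by H\"older's inequality. Since $m^N=\jap x^{-1}$, this proves \eqref{low}. In case (A), \eqref{low} is immediate from \eqref{H}.
\end{proof}

\begin{lem}\label{class}
Let $V$ be as in Theorem~\ref{main}, allowing $\gamma=1$, and assume {\rm(i)}. Then {\rm(A)} or {\rm(B)} holds, or else $\rho=2$ and there is a bounded positive solution, so that {\rm(C)} holds if $\gamma>1$. In case {\rm(C)}, after a reflection, $\varphi(+\infty)>0$, and for some $\delta\in(0,\frac12)$,
\begin{equation}\label{Cphi}
|\varphi(x)-\varphi(\pm\infty)|+\jap x|\varphi'(x)|+\int_{|y|\ge|x|}|(yq)'|\,dy\les\jap x^{-\delta},\qquad\pm x\ge0 .
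\end{equation}
Moreover, $xq\to0$ at both ends if $\varphi(-\infty)>0$. For $x\le y$ one has $\varphi(x)\les\varphi(y)$ and
\begin{equation}\label{Cbern}
|f(x)|\les|f(y)|+\int_x^y|Af|,\qquad|\psi(y)|\les|\psi(x)|+\int_x^y|A^*\psi| ,
\end{equation}
and \eqref{H} holds with $\sigma_0=\frac14$.
\end{lem}
\begin{proof}
If $\rho<2$, testing $\cL\ge0$ on wide bumps gives $c_\pm>0$, and (B) follows. Let $\rho=2$. Applying \eqref{ric} to $xq-\frac12$ in the variable $\log|x|$, we find that $xq\to a_\pm$ at $\pm\infty$, with $a_\pm^2-a_\pm=c_\pm$.

Suppose that $\max a_\pm>0$. Take any $\sigma_0\in(\frac12,1]$ such that $\sigma_0-\frac12$ is less than $\max a_\pm$ and different from $\min a_\pm$. Put $h=\varphi^{-2}\int_{x_0}^x\varphi^2\jap y^{-2\sigma_0}dy$. Here $x_0=0$ if $\sigma_0-\frac12<\min a_\pm$, and otherwise $x_0$ is the end with the smaller exponent. Then $|h|\les\jap x^{1-2\sigma_0}$, and
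\[
\|\jap x^{-\sigma_0}f\|^2=-2\operatorname{Re}\int h\bar fAf\les\|Af\|\,\|\jap x^{-\sigma_0}f\|^{2-1/\sigma_0}\|f\|^{1/\sigma_0-1}.
\]
This is \eqref{H}, so (A) holds.

Suppose that $\max a_\pm\le0$. With $\beta=xq$, $a=a_+$ and $e=xV-c_+/x$, we have $\beta'=x^{-1}(1-a-\beta)(\beta-a)+e$. As $\beta$ is bounded, $|\beta(x)-a|\le\int_x^\infty(x/y)^{1/2}|e|\,dy$ for large $x$. Hence $\int_x^\infty(|\beta-a|/y+|\beta'|)\,dy\les\int_x^\infty|e|$, and $x^{-a}\varphi$ has a positive limit. The same holds at $-\infty$, so $\varphi$ is bounded. Under (C) one exponent vanishes, say $a_+$, and \eqref{Cphi} and $\varphi(x)\les\varphi(y)$ follow. Integrating $(f/\varphi)'=Af/\varphi$ and $(\varphi\psi)'=-\varphi A^*\psi$ gives \eqref{Cbern}. This implies $\|f\|_\infty^2\les\|f\|\|Af\|$. Combining it with $\|\jap x^{-1/4}f\|\les D^{1/4}\|f\|_\infty+D^{-1/4}\|f\|$ and optimizing in $D$ gives \eqref{H}.
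\end{proof}

\subsection{Bounds on the linear evolution}

Let $r_\La=K_0\La^{-N}$ for $\La\le1$, with $K_0$ large, and $r_\La=0$ for $\La>1$.

\begin{lem}\label{smooth}
In all three cases, let $u=e^{-it\cL}u_0$, where $\|u_0\|=1$ and $u_0$ has spectrum in $[\La^2/16,16\La^2]$. Then
\[
\sup_{|x|\ge r_\La}\int_\R(|u|^2+\La^{-2}|Au|^2)\,dt\les\La^{-1},\qquad
\int_\R\int_{|x|\le2r_\La}(|u|^2+\La^{-2}|Au|^2)\,dx\,dt\les r_\La\La^{-1}.
\]
The same holds for $\tL$ and $A^*$ in place of $\cL$ and $A$.
\end{lem}
\begin{proof}
The last claim follows by applying $A$. Kato's criterion \cite[Theorem XIII.25]{RS} states that if $\|T\one_I(\cL)\|^2\le C|I|$ for all intervals $I$, then $\int\|Te^{-it\cL}f\|^2dt\le2\pi C\|f\|^2$. By subadditivity, arbitrarily short intervals suffice. So let $\|f\|=1$ and let $f$ have spectrum in $[E,E+\delta]$, $E\simeq\La^2$. We may discard terms $O_\La(\delta^2)$, and must prove
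\begin{equation}\label{quasi}
\sup_{|x|\ge r_\La}(\La^2|f|^2+|Af|^2)\les\delta\La,\qquad\int_{|x|\le2r_\La}(\La^2|f|^2+|Af|^2)\les r_\La\delta\La .
\end{equation}
Put $e=(\cL-E)f$, so $\|e\|\le\delta$, and $\cE=|f'|^2+(E-V_0)|f|^2$. Then
\begin{equation}\label{side}
\cE'=-V_0'|f|^2+2\operatorname{Re}\big((V_1f-e)\bar f'\big),\qquad\cE(\pm\infty)=0 .
\end{equation}
Consider a half-line on which $|V_0|\le E/2$ and $m\le L\La$. There $\|f'\|_{L^2}\les_L\La$ and $\int(|V_0'|/E+|V_1|/\La)\les_L1$. Gronwall's inequality gives $\cE\les_L\delta\La$. If $\La$ is bounded below, the bound extends over the remaining compact interval by Gronwall's inequality for $|f'|^2+E|f|^2$. This proves the first half of \eqref{quasi}, and the second half unless $\La$ is small.

Let $\La$ be small and $\chi_1=\chi(x/2r_\La)$. The identity $\|A(\chi_1f)\|^2=\operatorname{Re}\jap{\cL f,\chi_1^2f}+\|\chi_1'f\|^2$ gives
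\[
\|A(\chi_1f)\|^2\les\La^2\|\chi_1f\|^2+r_\La\delta\La .
\]
So it suffices to show that $\La^2\|\chi_1f\|^2\les r_\La\delta\La$. If $\rho=2$, then \eqref{H} bounds the $L^2$ norm of $f$ on $\{m\ge L\La\}$ by $CL^{-\sigma_0}(\|\chi_1f\|+\La^{-1}\|A(\chi_1f)\|)$. For large $L$ the resulting term can be absorbed, and on the complement we use the pointwise bound.

In case (B), it suffices to show that $I=\int\jap x^{-1}m^2|f|^2\les\delta\La$. For $|x|\le r_\La$, the integral of $|V-E|$ over $I_x=\{|y-x|\le1/m(x)\}$ is $O(m(x))$. Rescaling the equation for $f$ to a unit interval gives
\[
|f(x)f'(x)|\les m(x)^2\int_{I_x}|f|^2+O_\La(\delta^2).
\]
By \eqref{V1}, $\jap x\int_{I_x}|V_1|\to0$ as $|x|\to\infty$. Hence $\int_{L\le|x|\le r_\La}|V_1ff'|\le o_L(1)I+O_\La(\delta^2)$. The region $|x|\ge r_\La$ contributes $O(\delta\La)$, and $\|f'\|\les\La$ by \eqref{hardy}. Integrating \eqref{side} over $|x|\ge L$, with $L$ large, we obtain
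\[
I\les_L\sup_{|x|\le L}|f|^2+\delta\La .
\]
Finally, \eqref{hardy} gives $\sup_{|x|\le L}|f|\les_L\|m^{1+N/2}\cL f\|\le EI^{1/2}+\delta$. For small $\La$ this can be absorbed.
\end{proof}

\section{The twisted Galilei field, and comparison between frequency and velocity}\label{s3}

In this section and the next we assume (A) or (B). For $t\ge1$ put
\[
\lambda=t^{-1/(N+1)},\qquad R=t\lambda=\lambda^{-N}\ge\sqrt t,\qquad\omega=(R/|x|)^{1+\rho/2}=t|x|^{-1-\rho/2}.
\]
Thus $m(R)\simeq\lambda$: a particle with momentum $\lambda$ is reflected at distance about $R$ from the origin. If $\rho=2$, put $S_0=x^2/4t$, $\xi=x/2t$ and $Z_0=0$. Otherwise these are supplied by the next lemma.

\begin{lem}\label{HJ}
In case {\rm(B)} there are $Z_0$ and smooth functions $S_0,\xi$ on $\{t\ge1,\ |x|\ge Z_0R\}$ with
\[
-\p_tS_0=(\p_xS_0)^2+V_0=\xi^2,\qquad S_0=\frac{x^2}{4t}(1+O(\omega)),\qquad\xi=\frac x{2t}(1+O(\omega)).
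\]
The $O$-terms keep their size under $x\p_x$ and $t\p_t$.
\end{lem}
\begin{proof}
By reflection, assume $x>0$. For $K_1$ large and $x\ge K_1\xi^{-N}>0$, set
\[
\Phi(x,\xi)=x\xi+\int_{K_1\xi^{-N}}^x\big(\sqrt{\xi^2-V_0(y)}-\xi\big)\,dy .
\]
The integrand is $O(y^{-\rho/2})$. So the integral is $O(x^{1-\rho/2})$, also after applying $x\p_x$ and $\xi\p_\xi$. If $Z_0$ is large and $x/4t\le\xi\le x/t$, the equation $2t\xi=\p_\xi\Phi$ reads $2t\xi=x(1+O(\omega))$. The implicit function theorem gives $\xi(t,x)$, and we take $S_0=\Phi(x,\xi)-t\xi^2$.
\end{proof}

Let $Z\gg Z_0+1$ be a large parameter and $\zeta=1-\chi(x/ZR)$. Define
\begin{gather*}
S=\frac{x^2}{4t}+\zeta\Big(S_0-\frac{x^2}{4t}\Big),\qquad B=-\p_tS,\qquad\kappa=i\p_xS-\zeta q_0,\qquad J=t(A-\kappa),\\
W_0=1+\Big(\frac t{|x|+R}\Big)^N,\qquad G=B+\kappa'+\kappa^2+2q\kappa,\qquad F=tG'-it\,q_0\p_t\zeta .
\end{gather*}
In case (A) this is simply $J=tA-ix/2$ and $F=i(xq)'$. In general, with constants independent of $Z$,
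\begin{equation}\label{Zsmall}
|it^{-1}-2\kappa'|\les(Zt)^{-1},\qquad B=\frac{x^2}{4t^2}\big(1+O(Z^{-1})\big).
\end{equation}
All other constants may depend on $Z$. Call a function $F$ \emph{admissible} if, uniformly in $t$,
\begin{equation}\label{adm}
|\jap{Ff,\psi}|\les\|Af\|\|\psi\|+\|f\|\|A^*\psi\|,\qquad f,\psi\in H^1 .
\end{equation}

\begin{lem}\label{ident}
With $F_1=t\kappa''+2t(q\kappa)'$, one has
\begin{equation}\label{elliptic}
\cL-B=t^{-1}(A^*-\kappa)J-G,\qquad t(\tL\kappa-\kappa\cL)=-2t\kappa'A-F_1 .
\end{equation}
If $i\p_tu=\cL u$, then $v=Ju$ solves
\begin{equation}\label{veq}
(i\p_t-\tL)v=(it^{-1}-2\kappa')v-Fu .
\end{equation}
The functions $F$, $t\p_tF$ and $F_1$ are admissible, and
\begin{equation}\label{FG}
|\kappa|\les|x|/t,\qquad|G|\les t^{-2}(|x|+R)W_0,\qquad|F|\les m\one_{|x|\le2ZR}+\jap x^{-1}+g .
\end{equation}
\end{lem}
\begin{proof}
The identities \eqref{elliptic} follow from $f'=Af+qf$. For \eqref{veq}, use $(i\p_t-\tL)Au=0$ and
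\[
(i\p_t-\tL)(\kappa u)=2\kappa'(A-\kappa)u+\big(i\p_t\kappa+(\kappa'+\kappa^2+2q\kappa)'\big)u,
\]
together with $i\p_t\kappa=B'-iq_0\p_t\zeta$. In case (A), the bounds follow from Lemma~\ref{qlem} and $G=i(\frac12+xq)/t$. Admissibility follows by integrating by parts, since $xq$ is bounded and
\begin{equation}\label{prod}
(f\bar\psi)'=Af\,\bar\psi-f\,\overline{A^*\psi}.
\end{equation}
In case (B), write $tG=tG_0+2(xq_1)(t\kappa/x)$. The factor $t\kappa/x$ is bounded. For $|x|\ge2ZR$ the Hamilton--Jacobi equation gives $G_0=\kappa'=O(t^{-1})$. For $|x|\le2ZR$ we have $tG_0=O(\jap xm)$. These three bounds are stable under $\jap x\p_x$ and $t\p_t$. With Lemma~\ref{qlem} this proves \eqref{FG}, and also $|F|+|t\p_tF|+|F_1|\les m+g$. Admissibility follows from \eqref{hardy} for the term $m$. For the term $g$ we bound $\|f\bar\psi\|_\infty$ by \eqref{prod}.
\end{proof}

The next lemma shows that, on functions controlled by $J$, the operator $\cL$ acts like multiplication by $B\approx(x/2t)^2$. It is our substitute for the frequency comparison in \cite[Section~3]{KSW}.

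\begin{lem}\label{compare}
Let $\phi\in C_c^\infty(\R)$ and $t\ge1$. Then
\begin{align}
\|\phi(\cL/\La^2)u-\phi(B/\La^2)u\|&\les(t\La)^{-1}(\|Ju\|+\|W_0u\|),&&\La\ge\lambda,\label{cmp1}\\
\|J\phi(\cL/\La^2)u-\phi(\tL/\La^2)Ju\|&\les\|(\cL+\La^2)^{-1/2}u\|,&&\La>0.\label{cmp2}
\end{align}
\end{lem}
\begin{proof}
The Helffer--Sj\"ostrand formula \cite[Section~2.2]{Dav} writes $\phi(T)$, for self-adjoint $T$, as an integral of $(T-z)^{-1}$ against a compactly supported density that vanishes to any prescribed order on $\R$. So it suffices to treat $\La^2(\cL-\La^2z)^{-1}$ for bounded $z$, and we may ignore powers of $|\operatorname{Im}z|^{-1}$.

Let $f=(B-\La^2z)^{-1}u$, $y=\La+|x|/t$ and $h=|Ju|+W_0|u|$. Since $1/y\le W_0$, we have $|Jf|\les y^{-2}h$. By \eqref{FG}, $t^{-1}|\kappa Jf|+|Gf|\les(ty)^{-1}h$. The first identity in \eqref{elliptic} now gives
\[
\|(\cL-\La^2z)^{-1}u-f\|=\|(\cL-\La^2z)^{-1}(\cL-B)f\|\les t^{-1}\La^{-3}\|h\| ,
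\]
which proves \eqref{cmp1}. Next, by the second identity,
\[
J(\cL-\La^2z)^{-1}-(\tL-\La^2z)^{-1}J=(\tL-\La^2z)^{-1}(2t\kappa'A+F_1)(\cL-\La^2z)^{-1}.
\]
Since $t\kappa'$ is bounded and $F_1$ is admissible, \eqref{cmp2} follows.
\end{proof}

Define
\[
\cM(u)=\|u\|+\sum_{\La\in2^{\mathbb Z}}\La^{-N}\|P_\La u\|,\qquad\|u\|_{X_t}=\|Ju\|+\cM(u).
\]
The linear flow conserves $\cM$. We have $W_0\les1+\sum\La^{-N}\one_{|x|\le t\La}$, where the sum is over $\La=2^j\lambda\le1$, $j\ge0$. Applying \eqref{cmp1} with $\phi=\chi$ at the frequencies $L\La$ gives
\[
\|W_0u\|\les L^N\cM(u)+L^{-1}(\|Ju\|+\|W_0u\|).
\]
Taking $L$ large, we conclude that
\begin{equation}\label{W0}
\|W_0u\|\les\|u\|_{X_t}.
\end{equation}

\begin{prop}\label{linear}
Given $\theta>0$, there is $Z$ such that for all $1\le t'\le t$,
\[
\|e^{-i(t-t')\cL}u\|_{X_t}\les(t/t')^\theta\|u\|_{X_{t'}} .
\]
\end{prop}
\begin{proof}
Only frequencies $\La\ge\lambda(t)$ in $\cM$ will be used, and that part of $\cM$ is continuous on $L^2$. So we may take $u\in C_c^\infty$. The linear solution, again called $u$, is then continuous in $H^1\cap\jap x^{-1}L^2$, and \eqref{veq} may be tested against $\psi=e^{-it\tL}\psi_0$ with $\|\psi_0\|=1$ and $\psi_0$ of bounded spectrum. We claim that for $1\le T\le T'\le2T$ and large $L$,
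\begin{equation}\label{claim}
\Big|\int_T^{T'}\jap{Fu,\psi}\,dt\Big|\le C_{L,Z}\,\cM(u)+C_ZL^{-1}\sup_{[T,2T]}\|v\| .
\end{equation}
Granting this, choose $Z$ and then $L$ large. Then \eqref{veq} and \eqref{Zsmall} give $\sup_{[T,2T]}\|v\|\le2^\theta\|v(T)\|+C\cM(u)$, and the proposition follows by iteration.

To prove \eqref{claim}, evaluate $\lambda$ and $R$ at time $T$. Put $\La_j=2^jL\lambda$ for $j\ge0$, and
\[
u_{\le j}=\chi(\cL/\La_j^2)u,\qquad u_0=u_{\le0},\qquad u_j=u_{\le j}-u_{\le j-1}.
\]
Decompose $\psi$ in the same way using $\tL$.

\emph{Separated frequencies.} If $F$ were independent of time, we would have
\[
\jap{Fu_j,\psi_{\le j-2}}=i\frac d{dt}\sum_{n\ge0}\jap{F\cL^{-n-1}u_j,\tL^n\psi_{\le j-2}} .
\]
By \eqref{adm}, the $n$th term is $O(2^{-n}\La_j^{-1}\|u_j\|)$. The time dependence of $F$ adds the same series with $\p_tF$, and $t\p_tF$ is admissible. So this pair contributes $O(\La_j^{-1}\|u_j\|)$. In the same way, $\jap{Fu_{\le j-2},\psi_j}$ contributes $O(\La_j^{-1}\|u_{\le j-2}\|)$. The sum over $j$ is $O(\cM(u))$.

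\emph{Lowest frequencies.} By \eqref{adm}, the pairs $(u_j,\psi_k)$ with $j,k\le1$ contribute at most $CT\La_0\|P_{4\La_0}u\|\les T\La_0^{N+1}\cM(u)=L^{N+1}\cM(u)$.

\emph{Comparable frequencies.} Let $j,k\ge1$, $|j-k|\le1$ and $\La=\La_j$. First apply \eqref{adm} to $\chi(x/r_\La)u_j$ and $\chi(x/r_\La)\psi_k$, if $r_\La>0$. By Lemma~\ref{smooth} this part contributes $O(r_\La\|u_j\|)$. What remains is supported in $|x|\ge r_\La$, where we use \eqref{FG}.
\begin{itemize}
\item By Lemma~\ref{smooth}, the term $g$ contributes $O(\La^{-1}\|u_j\|)$.
\item Let $F_2=m\one_{|x|\le4ZR}+\jap x^{-1}$. On $|x|\ge T\La/2$ we have $F_2\les(T\La)^{-1}$, which again gives $O(\La^{-1}\|u_j\|)$.
\item On $r_\La\le|x|\le T\La/2$ we have $B<\La^2/4$. By \eqref{cmp1} and \eqref{W0}, the $L^2_x$ norm of $u_j$ there is $O((T\La)^{-1}\|u\|_{X_t})$. Also $\int_{|x|\ge r_\La}F_2^2\les\La R\lambda$, so Lemma~\ref{smooth} bounds the $L^2_{t,x}$ norm of $F_2\psi_k$ there by $C(R\lambda)^{1/2}=CT^{1/2}\lambda$. The contribution is $O(\lambda\La^{-1}\sup_t\|u\|_{X_t})$.
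\end{itemize}
The last contributions sum to $O(L^{-1}\sup_t\|u\|_{X_t})$, and all the others sum to $O(\cM(u))$. This proves \eqref{claim}.
\end{proof}

On bounded time intervals we use instead the \emph{plain} definitions $S=x^2/4t$, $J=tA-ix/2$ and $\|u\|_{X_t}=\|Ju\|+\|u\|$, which make sense in all three cases. Then \eqref{veq} reads $(i\p_t-\tL)v=-i(xq)'u$, with $(xq)'\in L^1+L^\infty$. The Strichartz estimates give
\begin{equation}\label{short}
\|e^{-i(t-t')\cL}u\|_{X_t}\les_T\|u\|_{X_{t'}},\qquad0\le t'\le t\le T .
\end{equation}

\section{Estimates on the nonlinear source term}\label{s4}

Fix $\frac12<\sigma<\sigma_0$, and write $f=e^{-iS}u$. For $t\ge1$ put
\[
W=1+\min\big(tm,(t/\jap x)^N\big).
\]
We have $W\gtrsim W_0+t/\jap x$ and $t|W'|\les W^2$. Moreover $W\simeq W_0$ for $|x|\ge R$, and $W\simeq tm\gtrsim R$ for $|x|\les R$. For $t<1$ use the plain definitions and $W=1$. For $0<\tau\le1$ let $w_\tau=\tau W/(1+\tau W)$, and define
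\[
\Omega(\tau,u)=\|w_\tau f\|+\sup_{|y|\le t\tau}\|f(\cdot+y)-f\|,\qquad\|u\|_{\sigma,t}=\sup_{0<\tau\le1}\tau^{-\sigma}\Omega(\tau,u).
\]
At $t=1$ the two conventions give equivalent norms, since $S-x^2/4$ is Lipschitz and $W\simeq1$. Set $\|u\|_{\sigma,0}=\|\jap x^\sigma u\|$.

\begin{prop}\label{frac}
With $\theta$ and $Z$ as in Proposition~\ref{linear}, for $0\le t'\le t$ and $t>0$,
\[
\|e^{-i(t-t')\cL}u\|_{\sigma,t}\les(\jap t/\jap{t'})^\theta\|u\|_{\sigma,t'},\qquad\|\cN(u)\|_{\sigma,t}\le3\|u\|_\infty^2\|u\|_{\sigma,t}.
\]
\end{prop}
\begin{proof}
The second bound is immediate from the definition. For the first, we show that $\|\cdot\|_{\sigma,t}$ is a real interpolation norm between $L^2$ and $X_t$. Put $\|u\|_Y=\|Ju\|+\|Wu\|$. We treat $t\ge1$ first.

\emph{Step 1: smoothing.} Since $t|q-\zeta q_0|\les W$, the functions $|Ju|$ and $t|f'|$ differ by $O(W|f|)$. We have $(1-w_\tau)\tau W=w_\tau$ and $t\tau|w_\tau'|\les w_\tau^2$. In particular, $w_\tau$ takes comparable values at points a distance $O(t\tau)$ apart. Let $\tilde u_\tau=e^{iS}(1-w_\tau)(\eta_{t\tau}*f)$, where $\eta_d=d^{-1}\eta(\cdot/d)$. Then
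\begin{equation}\label{K}
\|u-\tilde u_\tau\|+\tau\|\tilde u_\tau\|_Y\les\Omega(\tau,u)\les\|w_\tau u\|+\tau\|Ju\| .
\end{equation}
For the second inequality, write $f=w_\tau f+(1-w_\tau)f$ and differentiate the second summand.

\emph{Step 2: low frequencies.} We claim that
\begin{equation}\label{lowY}
\|u\|\le\tau\le1,\quad\|u\|_Y\le1,\quad\La^N\le\tau\qquad\Longrightarrow\qquad\|P_\La u\|\les\tau^{1-\sigma_0}\La^{N\sigma_0}.
\end{equation}
If $\La\ge\lambda$, then \eqref{cmp1} gives $\|P_\La u\|\les\|\one_{|x|\le4t\La}u\|+(t\La)^{-1}\les\La^N$, which suffices. Let $\La<\lambda$ and $D=\max(R,\tau^{-1})$. Then $\|\chi(x/D)u\|\les D^{-1}$. By \eqref{low}, this piece contributes $O(\La^{N\sigma_0}D^{\sigma_0-1})$, as required. For the remaining piece $u_1=(1-\chi(x/D))u$, put $f_j=B^{-j}u_1$, fix $n\ge N/2$, and write
\[
P_\La u_1=P_\La\cL^nf_n+\sum_{j=1}^nP_\La\cL^{j-1}(B-\cL)f_j .
\]
On the support of $u_1$ we have $B\simeq(x/t)^2\ge\La^2$. So the first term is $O(\La^N\|Wu\|)$. Let $h=|Ju|+W|u|$. On $|x|\ge R$ we have $t/x^2\les m^{N-1}$, so \eqref{FG} gives
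\[
t^{-1}|Jf_j|\les\La^{2-2j}m^{N-1}h,\qquad t^{-1}|\kappa Jf_j|+|Gf_j|\les\La^{2-2j}\one_{|x|\ge D}|x|^{-1}h .
\]
By \eqref{elliptic} and \eqref{low}, each term of the sum is $O(\La^N+\La^{N\sigma_0}D^{\sigma_0-1})$. This proves \eqref{lowY}.

\emph{Step 3: decomposition.} Let $\|u\|_{\sigma,t}\le1$. By \eqref{K}, $u$ is a sum over dyadic $\tau\le1$ of functions with $L^2$ norm $O(\tau^\sigma)$ and $Y$ norm $O(\tau^{\sigma-1})$. Since $\sigma<\sigma_0$, \eqref{lowY} yields $\|P_\La u\|\les\La^{N\sigma}$ for all $\La$. Given $\tau$, let $\La=\tau^{1/N}$ and $\hat u_\tau=(1-\chi(\cL/\La^2))\tilde u_\tau$. For $\La'\ge\La$ we have $\|P_{\La'}\tilde u_\tau\|\les\min(1,\La')^{N\sigma}$. Hence
\[
\|u-\hat u_\tau\|\les\tau^\sigma,\qquad\cM(\hat u_\tau)+\|(\cL+\La^2)^{-1/2}\tilde u_\tau\|\les\tau^{\sigma-1}.
\]
By \eqref{cmp2}, also $\|J\hat u_\tau\|\les\tau^{\sigma-1}$. Taking differences, we obtain
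\begin{equation}\label{dec}
u=\sum_{\tau\le1\text{ dyadic}}u^\tau,\qquad\|u^\tau\|+\tau\|u^\tau\|_{X_t}\les\tau^\sigma .
\end{equation}

\emph{Step 4: the converse.} Suppose that $\|u\|\le\tau$ and $\|u\|_{X_t}\le1$. We claim that
\begin{equation}\label{conv}
\Omega(\tau',u)\les\tau\min(1,\tau'/\tau)^{\sigma_0}.
\end{equation}
We may assume $\tau'\le\tau$. By \eqref{K} it suffices to bound $\|w_{\tau'}u\|$. The region $|x|\ge R$ gives $O(\tau')$ by \eqref{W0}. Put $f_0=\chi(x/R)f$. Then $t\|Af_0\|\les\|Ju\|+\|W_0u\|\les1$, and \eqref{H} gives
\[
\|w_{\tau'}f_0\|\les(\tau't)^{\sigma_0}\|m^{\sigma_0}f_0\|\les\tau'^{\,\sigma_0}\tau^{1-\sigma_0}.
\]
This proves \eqref{conv}.

Now decompose $u$ at time $t'$ by \eqref{dec}, apply Proposition~\ref{linear} to each piece, and use \eqref{conv} at time $t$. The sum $\sum_\tau\tau^\sigma\min(1,\tau'/\tau)^{\sigma_0}$ is $O(\tau'^{\,\sigma})$, which proves the first bound for $t'\ge1$. For times in $(0,1]$ the plain norm $X_t$ is equivalent to $Y$, so \eqref{dec} and \eqref{conv} follow directly from \eqref{K}. At time $0$, \eqref{dec} is the dyadic decomposition in $\jap x$. We conclude with \eqref{short}.
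\end{proof}

We also need the following embeddings. The averages of $f$ over nested intervals of lengths $t\tau$ and $t\tau/2$ differ by $O((t\tau)^{-1/2}\tau^\sigma\|u\|_{\sigma,t})$. Summing these differences gives
\begin{equation}\label{emb}
\sqrt t\,|f(x)-f(y)|\les\Big|\frac{x-y}t\Big|^{\sigma-\frac12}\|u\|_{\sigma,t},\qquad\sqrt t\,|u(x)|\les W(x)^{\frac12-\sigma}\|u\|_{\sigma,t}.
\end{equation}
For the second bound we start from $\tau=1/W(x)$, for which $w_\tau\simeq1$ near $x$.

\section{Leading order asymptotics via wave packets}\label{s5}

This section applies in all three cases, and follows~\cite{IT,St,KSW}. Let $u$ solve \eqref{nls}, and let $f=e^{-iS_0}u$. Define the ray $x_k(t)$ by $\xi(t,x_k(t))=k$. By Lemma~\ref{HJ},
\begin{equation}\label{transport}
(\p_t+2\p_xS_0\,\p_x)\xi=0,\qquad(\p_t+2\p_xS_0\,\p_x+\p_x^2S_0)\,\xi_x^{1/2}=0 .
\end{equation}
For $Z_0$ large, rays do not leave the region $|x|\ge Z_0R$ as $t$ increases. Along a ray, $2t\xi_x-1=O(\omega)$ decays like a power of $t$. So there is a unique function $\ell(t,k)$ with $\p_t\ell=\xi_x(t,x_k(t))$ and $\ell-\frac12\log t\to0$. The asymptotic state is
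\begin{equation}\label{uas}
\uas(t,x)=\one_{|x|\ge Z_0R}\;\xi_x^{1/2}\exp\big(iS_0-i\mu|u_\infty(\xi)|^2\ell(t,\xi)\big)\,u_\infty(\xi).
\end{equation}

Let $K$ be large, depending on $Z$ in case (B), and put $\cO_t=\{|k|\ge K\lambda(t)\}$. For $k\in\cO_t$ define
\begin{gather*}
\Gamma_k=\xi_x^{1/2}\sqrt t\,\eta\big(\sqrt t(\xi-k)\big),\qquad\alpha(t,k)=\int f\,\Gamma_k\,dx,\\
o(t,k)=\int_{|y|\le3\sqrt t}|f(x_k+y)-f(x_k)|\,dy+\frac t{|x_k|}|f(x_k)| .
\end{gather*}
The function $\Gamma_k$ is bounded and supported in $|x-x_k|\le3\sqrt t$, and there $S=S_0$.

\begin{lem}\label{packet}
For $k\in\cO_t$, with constants independent of $K$,
\begin{gather*}
|\alpha-(\xi_x^{-1/2}f)(t,x_k)|\les o,\qquad i\p_t\alpha=\mu\,(\p_t\ell)|\alpha|^2\alpha+\cR,\\
\cR=\cR_1+\cR_2,\qquad|\cR_1|\les(t^{-1}+\|u\|_\infty^2)\,o .
\end{gather*}
If $\sqrt{t'}\,|u(t',x)|\le C_1t'^{\,d}(\jap x/t')^{\sigma-1/2}$ for $t\le t'\le T_1$, where $0\le d<\frac12\le\sigma\le1$, then
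\begin{equation}\label{R2}
\int_t^{T_1}|\cR_2|\,dt'\les C_1|k|^{\sigma-\frac52}\,t^{d-1}.
\end{equation}
\end{lem}
\begin{proof}
Changing variables to $\xi$ gives $\int\Gamma_k\,dx=\xi_x(t,x_k)^{-1/2}(1+O(\sqrt t/|x_k|))$, which proves the first bound. The equation for $f$ is
\[
i(\p_t+2\p_xS_0\,\p_x+\p_x^2S_0)f=-\p_x^2f+V_1f+\mu\cN(f).
\]
By \eqref{transport}, with $\tilde\eta(y)=(y\eta(y))'$,
\[
i\p_t\alpha=\int f\Big(\frac{i\,\xi_x^{1/2}}{2\sqrt t}\,\tilde\eta\big(\sqrt t(\xi-k)\big)-\p_x^2\Gamma_k\Big)dx+\mu\int\cN(f)\Gamma_k\,dx+\int V_1f\,\Gamma_k\,dx .
\]
The large bracket is $O(t^{-1})$, and its integral is $O(1/|x_k|)$ because $\int\tilde\eta=0$. So the first term is $O(o/t)$. Freezing $f$ at $x_k$, we see that the second term is $\mu\xi_x\cN(\alpha)+O(\|u\|_\infty^2o)$. The third term is $\cR_2$. For fixed $x$, the times with $|x-x_k(t')|\le3\sqrt{t'}$ satisfy $t'\simeq|x/k|$ and form a set of measure $O(\sqrt{t'}/|k|)$. Therefore
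\[
\int_t^{T_1}|\cR_2|\,dt'\les C_1|k|^{\sigma-\frac32}\int_{|x|\gtrsim t|k|}|V_1|\,|x/k|^d\,dx,
\]
and \eqref{R2} follows from \eqref{V1}.
\end{proof}

\begin{cor}\label{integrate}
Let $p\in\{2,\infty\}$ and $\beta>0$, and put $e(t,k)=\int_t^\infty|\cR|\,dt'$. Suppose that, for $t\ge1$, $\sqrt t\|u\|_\infty\les\eps\le1$ and
\begin{equation}\label{hyp}
\|o\|_{L^p(\cO_t)}+\|e\|_{L^p(\cO_t)}+t^{\frac12-\frac1p}\|u\|_{L^p(|x|\le8KR)}\les\eps t^{-\beta}.
\end{equation}
Then $t^{\frac12-\frac1p}\|u-\uas\|_{L^p}\les\eps t^{-\beta}$ for a unique $u_\infty\in L^2\cap L^\infty$.
\end{cor}
\begin{proof}
We have $|\alpha|\les\eps$ and $|\p_t|\alpha||\le|\cR|$. So $|\alpha|$ has a limit $n(k)$, and $||\alpha|-n|\le e$. Then $|\p_t(\alpha e^{i\mu n^2\ell})|\les e/t+|\cR|$. Hence $\alpha e^{i\mu n^2\ell}$ converges to some $u_\infty$ with $|u_\infty|=n$, and the error is $O(\eps t^{-\beta})$ in $L^p(\cO_t)$. With Lemma~\ref{packet} this proves the estimate where $\xi\in\cO_t$.

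The remaining region lies in $|x|\le8KR$, where $u$ is controlled by \eqref{hyp}. To control $\uas$ there, take $t'=2^jt$, $j\ge1$. On the shell $\cO_{t'}\setminus\cO_{t'/2}$ we have
\[
|u_\infty|\les(e+o)(t',k)+\sqrt{t'}\,|u(t',x_k(t'))|,\qquad|x_k(t')|\le8KR(t').
\]
Now use \eqref{hyp} and sum over $j$. Finally, $u_\infty\in L^2$ by mass conservation and Fatou's lemma. It is unique because $|u|$ determines $|u_\infty|$, and then $u$ determines $u_\infty$.
\end{proof}

\section{Global bounds and modified scattering}\label{s6}

\begin{thm}\label{thmAB}
Assume {\rm(A)} or {\rm(B)}, and let $\frac12<s\le\sigma_0$ and $\delta>0$. There is $\eps_0>0$ such that, if $\|\jap x^su_0\|\le\eps\le\eps_0$, the solution of \eqref{nls} satisfies $\|u(t)\|_\infty\les\eps t^{-1/2}$ for all $t>0$. Moreover, there is a unique $u_\infty\in L^2\cap L^\infty$ such that for $t\ge1$,
\[
\|u-\uas\|_{L^\infty}\les\eps t^{-\frac14-\frac s2+\delta},\qquad\|u-\uas\|_{L^2}\les\eps t^{-\frac s2+\delta}.
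\]
\end{thm}
\begin{proof}
Take $\sigma\in(\frac12,s)$ close to $s$, and put $\beta_p=\frac\sigma2-\frac14+\frac1{2p}$. Take $\theta>0$ small, with $2\theta<\beta_\infty$.

On short time intervals the Picard iterates are uniformly small in $L^2_tL^\infty_x$. By Proposition~\ref{frac} they are uniformly bounded in $\|\cdot\|_{\sigma,t}$. This norm is lower semicontinuous on $L^2$, so $\|u(t)\|_{\sigma,t}$ is locally bounded. By \eqref{emb}, $\|u(t)\|_\infty$ is then continuous for $t>0$. Duhamel's formula, Proposition~\ref{frac} and Gronwall's inequality give
\[
\|u(t)\|_{\sigma,t}\les\eps\jap t^\theta\exp\Big(C\int_0^t\|u\|_\infty^2\,dt'\Big).
\]
Since $\|u\|_{L^4(0,1;L^\infty)}\les\eps$, this and \eqref{emb} prove the decay estimate for $t\le1$.

Assume that $\sqrt t\|u\|_\infty\le\eps^{1/2}$ on $[1,T_1]$. For small $\eps$ we then have $\|u(t)\|_{\sigma,t}\les\eps t^{2\theta}$ there. Take $\tau=t^{-1/2}$. Then $w_\tau\gtrsim\min(1,\sqrt t/|x|)$ everywhere, and $w_\tau\gtrsim1$ for $|x|\le8KR$. Use the definition of $\Omega$ for $p=2$ and \eqref{emb} for $p=\infty$. This bounds the first and third terms in \eqref{hyp} by $C\eps t^{2\theta-\beta_p}$. By \eqref{emb}, the estimate \eqref{R2} applies with $d=2\theta$ and $C_1\les\eps$. Since $|k|\ge t^{-1/2}$ on $\cO_t$, it follows that
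\[
\Big\|\int_t^{T_1}|\cR|\,dt'\Big\|_{L^p(\cO_t)}\les\eps t^{2\theta-\beta_p}.
\]
Let $t_k\ge1$ be the first time at which $k\in\cO_t$. Either $t_k=1$ or $|x_k(t_k)|\le4KR(t_k)$. In both cases $|\alpha(t_k,k)|\les\eps$. Since $|\p_t|\alpha||\le|\cR|$, we get $|\alpha|\les\eps$ on $[t_k,T_1]$. By Lemma~\ref{packet} and the bound for $|x|\le8KR$, it follows that $\sqrt t\|u\|_\infty\les\eps$ on $[1,T_1]$. This closes the bootstrap. Corollary~\ref{integrate} with $\beta=\beta_p-2\theta$ finishes the proof.
\end{proof}

For $t\ge1$ the proof uses only that $\|u(1)\|_{\sigma,1}\les\eps$. So it also covers data $u(1)=e^{-i\cL}u_*$ with $\jap x^su_*$ small in $L^2$, as they are posed in~\cite{KSW}.

\section{Bounded resonances}\label{s7}

\begin{thm}\label{thmC}
Assume {\rm(C)}. There is $\eps_0>0$ such that $\|\jap xu_0\|\le\eps\le\eps_0$ implies
\[
\|u(t)\|_{L^\infty}\les\eps t^{-\frac12}\quad(t>0),\qquad\|u-\uas\|_{L^2}\les\eps t^{-\frac14}\quad(t\ge1),
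\]
for a unique $u_\infty\in L^2\cap L^\infty$. If $\varphi(+\infty)$ and $\varphi(-\infty)$ are positive and distinct, then $\sqrt t\,u(t,z\sqrt t)\to0$ locally uniformly in $z$.
\end{thm}

We use the plain field $J=tA-ix/2$, and $\delta$ is as in \eqref{Cphi}. Let $p_\pm=\varphi(\pm\infty)^2$, normalized so that $p_++p_-=1$. In formulas, $\pm$ is the sign of $x$. Put
\[
\nu=p_+p_-(p_--p_+),\qquad z=x/\sqrt t,\qquad M=e^{iz^2/4},\qquad u=t^{-1/2}MU,\qquad v=Ju=\sqrt t\,M\,AU .
\]
Write $\|\cdot\|_z=t^{-1/4}\|\cdot\|$ for the norm of $L^2(dz)$. The product rule for $J$ gives
\begin{equation}\label{vnl}
(i\p_t-\tL)v=-i(xq)'u+\mu(2|u|^2v+u^2\bar v)+2\mu tq\,\cN(u).
\end{equation}
By \eqref{short} and Picard iteration, $\|v\|+\sqrt t\|u\|_\infty\les_T\eps$ on $(0,T]$, and Duhamel's formula for \eqref{vnl} holds. For $1\ll T_0<T_1$ let
\[
\cA=\sup_{T_0\le t\le T_1}\big(\|U\|_\infty+\|v\|_z\big),
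\]
and assume that $\cA$ is small. Constants below are independent of $T_0$ and $T_1$ unless indicated.

\begin{lem}\label{point}
Let $\psi=e^{-it\tL}\psi_0$ with $\|\psi_0\|=1$, and let $1\le T\le T'\le2T$. Then
\[
\sup_x\|\psi(\cdot,x)\|_{L^2(T,2T)}\les T^{1/4}.
\]
Let $\varpi$ be a function of bounded variation with $\int_{|y|\ge|x|}|d\varpi|\les\jap x^{-\delta}$. If $p_->0$, assume also that $\varpi(+\infty)=\varpi(-\infty)$. If $\sqrt t\|\tilde u\|_\infty+\|J\tilde u\|_z\le1$ on $[T,T']$, then
\[
\Big|\int_T^{T'}\!\!\int\tilde u\,\bar\psi\,d\varpi\,dt\Big|\les T^{\frac14-\frac\delta{16}}.
\]
\end{lem}
\begin{proof}
Split $\psi=\psi_{\rm lo}+\psi_{\rm hi}$ at the energy $\La^2$. By \eqref{Cbern}, $\|\psi_{\rm lo}\|_\infty\les\La^{1/2}$. Applying \eqref{Cbern} between $-r_{\La'}$ and $x$ extends the first bound of Lemma~\ref{smooth} for $\psi$ to all $x$, at each dyadic frequency $\La'$. Summing, $\sup_x\|\psi_{\rm hi}\|_{L^2_t}\les\La^{-1/2}$. The choice $\La=T^{-1/2}$ proves the first claim.

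For the second claim, take $\La=T^{-1/2+\delta/8}$ and $D=T^{1/4}$. Then $\psi_{\rm hi}$ contributes $O(\La^{-1/2})$, which is acceptable. With $\Pi=\tilde u\bar\psi_{\rm lo}$ we have
\[
\Big|\int\Pi\,d\varpi\Big|\les|\varpi(+\infty)-\varpi(-\infty)|\,|\Pi(-D)|+\int_{-D}^D|\Pi'|+D^{-\delta}\|\Pi\|_\infty .
\]
Since $\|A\tilde u\|_{L^2(-D,D)}\les T^{-3/4}$, \eqref{prod} bounds the middle term by $CD^{1/2}(T^{-3/4}\La^{1/2}+T^{-1/2}\La)$. The last term is $O(T^{-1/2-\delta/4}\La^{1/2})$. The first term occurs only if $p_-=0$. In that case, integrating $(\overline M\tilde u/\varphi)'$ from $0$ to $-D$ gives
\[
|\tilde u(-D)|\les\varphi(-D)T^{-1/2}+D^{1/2}T^{-3/4}\les T^{-1/2-\delta/4}.
\]
Thus each of the three terms is $O(T^{-3/4-\delta/16})$.
\end{proof}

We now separate the zero frequency amplitude and the self-similar correction that it generates. Let
\[
\Theta(z)=\int_{|z|}^\infty e^{iy^2/4}dy,\qquad\Psi(z)=\int_0^{|z|}e^{-iy^2/4}\Theta(y)\,dy,\qquad h=\pm\frac{\nu\Psi}{p_\pm},\qquad v_*=\frac{\nu\Theta}\varphi ,
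\]
with $h=v_*=0$ if $\nu=0$. We have $|\Theta|\les\jap z^{-1}$ and $|\Psi|\les\log(1+|z|)$. Define the improper integral
\[
\cI(G)=\int e^{iz^2/4}G\,dz=\Theta(0)\big(G(0+)+G(0-)\big)+\int\sgn(z)\,\Theta\,\p_zG\,dz ,
\]
and put
\[
a(t)=\frac{\cI(\varphi U)}{\Theta(0)}=\frac1{\Theta(0)}\int\varphi u\,dx,\qquad v_1=v-\mu\cN(a)v_*,\qquad b=\|v_1\|_z,\qquad b_1=b+\cA t^{-\delta/16}.
\]

\begin{lem}\label{damp}
On $[T_0,T_1]$ one has $U=\varphi\,(a+d+\mu\cN(a)h)+U_2$, where $d=d(t)$, $U_2(t,0)=0$, and
\begin{equation}\label{U2}
|a|+|d|\les\cA,\qquad|d|+\|U_2/z\|_z+\|\p_zU_2\|_z\les b_1 .
\end{equation}
Moreover, there is an absolute constant $\Xi\in\mathbb C$ with $\operatorname{Im}\Xi\ge1$ such that
\begin{equation}\label{aode}
it\,\p_ta=\mu(p_+^2+p_-^2)\cN(a)-p_+p_-(p_+-p_-)^2\,\Xi\,|a|^4a+O(|\nu||a|^7+\cA^2b_1).
\end{equation}
\end{lem}
\begin{proof}
If $G(0)=0$, then $G(x)=\int_0^x\frac{\varphi(x)}{\varphi(y)}AG(y)\,dy$, and the kernel is bounded. Hardy's inequality gives
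\begin{equation}\label{G0}
\|G/z\|_z+\|\p_zG\|_z+|\cI(\varphi G)|\les\|\sqrt t\,AG\|_z .
\end{equation}
Also, by \eqref{Cphi}, if $P$ is a fixed polynomial in $h,\bar h$ and $j\ge1$, then
\begin{equation}\label{limit}
\cI(\varphi^{2j}P)=\cI(p_\pm^jP)+O(t^{-\delta/2}).
\end{equation}
Applying \eqref{G0} to $U-U(0)\varphi/\varphi(0)$ shows that $|a|\les\cA$. Define $d=U(0)/\varphi(0)-a$. Then
\[
\sqrt t\,AU_2=\overline M\Big(v_1+\mu\cN(a)\,\nu\,\Theta\Big(\frac1\varphi-\frac\varphi{p_\pm}\Big)\Big)
\]
has $\|\cdot\|_z$ norm $O(b_1)$, and \eqref{G0} gives the bounds on $U_2$. We have $\cI(p_\pm)=\Theta(0)$, and $\cI(p_\pm h)=0$ by oddness. Inserting the decomposition of $U$ in the definition of $a$ and using \eqref{limit}, we find $|d|\les b_1$.

Next, test \eqref{nls} against $\chi(x/n)\varphi$ and let $n\to\infty$. The commutator term is $O(n^{-1/2})$, so
\[
it\,\p_ta=\mu\,\Theta(0)^{-1}\cI(\varphi\,\cN(U)).
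\]
We have
\[
\big|\p_z\big[\varphi\,(\cN(U)-\cN(U-U_2))\big]\big|\les\cA^2\log^2(2+|z|)\big(|\p_zU_2|+|U_2/z|\big).
\]
So removing $U_2$ costs $O(\cA^2b_1)$. By \eqref{limit} and \eqref{U2}, so does replacing $\varphi^4$ by $p_\pm^2$ and removing $d$. Now expand
\[
\cN(a+\mu\cN(a)h)=\cN(a)+\mu|a|^4a\,(2h+\bar h)+\cdots ,
\]
where the omitted terms contribute $O(|\nu||a|^7)$. This gives \eqref{aode} with
\[
\Xi=\frac1{\Theta(0)}\int_0^\infty e^{iz^2/4}(2\Psi+\overline\Psi)\,dz .
\]
It remains to bound $\operatorname{Im}\Xi$. For $z>0$ we have $\Psi'(z)=\int_0^\infty e^{iy^2/4+izy/2}dy$. Rotating the contour and integrating in $z$,
\[
\Psi(z)=2i\int_0^\infty e^{-y^2/4}\big(1-\exp(-e^{-i\pi/4}zy/2)\big)\frac{dy}y .
\]
Thus $\Psi$ and $\overline\Psi$ extend from $z>0$ to entire functions, which grow at most logarithmically in the sector $0\le\arg z\le\pi/4$. We may therefore rotate to $z=e^{i\pi/4}r$. Since $\Theta(0)=\sqrt\pi e^{i\pi/4}$,
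\[
\operatorname{Im}\Xi=\frac2{\sqrt\pi}\int_0^\infty\!\!\int_0^\infty e^{-(r^2+y^2)/4}\Big[2\big(1-e^{-ry/2}\big)-\Big(1-\cos\frac{ry}2\Big)\Big]\frac{dy}y\,dr .
\]
The square bracket is at least $ry-\frac38r^2y^2$. Hence $\operatorname{Im}\Xi\ge\frac2{\sqrt\pi}\big(2\sqrt\pi-\frac32\sqrt\pi\big)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
A direct computation gives $(i\p_t-\tL)v_*=-\nu t^{-1/2}M\varphi\,(\sgn(x)\varphi^{-2})'$, where the derivative is a finite measure. Put $\varpi=\varphi^2+\nu\sgn(x)\varphi^{-2}$. The choice of $\nu$ ensures that $\varpi(+\infty)=\varpi(-\infty)$ if $p_->0$. By \eqref{vnl} and $2q\varphi^3=\varphi(\varphi^2)'$,
\begin{align*}
(i\p_t-\tL)v_1={}&-i(xq)'u+\mu\cN(a)t^{-1/2}M\varphi\,\varpi'\\
&+2\mu t^{-1/2}Mq\varphi^3\big(\cN(a+d)-\cN(a)\big)\\
&+2\mu t^{-1/2}Mq\big(\cN(U)-\cN((a+d)\varphi)\big)\\
&+\mu(2|u|^2v+u^2\bar v)-i\mu\,\p_t\cN(a)\,v_* .
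\end{align*}
Test this against $\psi$ on $[T,t]$, where $t\le2T$.
\begin{itemize}
\item Since $J(M\varphi)=0$, Lemma~\ref{point} bounds the first line by $C\cA T^{1/4-\delta/16}$.
\item Since $q\varphi^3\in L^1$, the first part of that lemma bounds the second line by $C\cA^2T^{1/4}\sup b_1$.
\item If $\nu\ne0$, then $|q|\les\jap x^{-1-\delta}$ and $\|\sqrt t\,qh\|_z\les t^{-\delta/2}$. With \eqref{U2}, the third line has $L^2$ norm $O(t^{-3/4}\cA^2b_1)$.
\item We have $|U|^2\les|a|^2\log^2(2+|z|)+\cA(|d|+|U_2|)$ and $|v_*|\les|\nu|\jap z^{-1}$. By \eqref{U2} and \eqref{aode}, the fourth line has $L^2$ norm $O(t^{-3/4}(|\nu||a|^5+\cA^2b_1))$.
\end{itemize}
Therefore
\[
(t/T)^{1/4}b(t)\le b(T)+C|\nu|\int_T^t|a|^5\frac{dt'}{t'}+C\cA^2\sup_{[T,t]}b+C\cA T^{-\delta/16}.
\]
Let $\mathcal B$ be the sum over $n\ge0$ of the suprema of $b$ over $[2^nT_0,2^{n+1}T_0]\cap[T_0,T_1]$. Since $2^{-1/4}<1$ and $\cA$ is small, summing the last inequality gives
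\[
\mathcal B\les b(T_0)+|\nu|\int_{T_0}^{T_1}|a|^5\frac{dt}t+\cA T_0^{-\delta/16}.
\]
On the other hand, \eqref{aode} shows that $t\p_t|a|\le-c|\nu||a|^5+C\cA^2b_1$, with $c>0$ depending only on $V$. Hence
\[
\sup|a|+|\nu|\int_{T_0}^{T_1}|a|^5\frac{dt}t\les|a(T_0)|+\cA^2(\mathcal B+\cA).
\]
Combining the two estimates,
\begin{equation}\label{aB}
\sup|a|+\mathcal B+|\nu|\int_{T_0}^{T_1}|a|^5\frac{dt}t\le C_{T_0}\eps+C\cA^3+C\cA T_0^{-\delta/16}.
\end{equation}
This controls $\|v\|_z\les b+|a|^3$. It also controls $U$ for $|z|\le4K$, where $|U|\les_K|a|+b_1$ by \eqref{U2}.

For the outer region, note that $|\p_zU|\les|v_1|+\cA/|z|$. Along the ray $z=2k\sqrt t$ we therefore have $o\les b+\cA/|z|$. Let $t_k\ge T_0$ be the first time with $k\in\cO_t$. By Lemma~\ref{packet}, and \eqref{R2} with $\sigma=\frac12$ and $d=0$,
\[
\int_{t_k}^{T_1}|\cR|\,dt\les\mathcal B+\cA/K .
\]
The value $\alpha(t_k,k)$ is bounded by $C_{T_0}\eps$ or by the size of $U$ on $|z|\le4K$. Altogether,
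\[
\cA\le C\cA/K+C_K\big(\cA^3+\cA T_0^{-\delta/16}\big)+C_{K,T_0}\,\eps .
\]
Choose $K$ large, then $T_0$ large, and then $\eps_0$ small. A continuity argument gives $\cA\les\eps$ for all $T_1$, which is the decay estimate.

We now have $\|\p_zU\|_{L^2_z(|z|\ge1)}\les\eps$. Together with \eqref{R2}, this gives \eqref{hyp} with $p=2$ and $\beta=\frac14$. Corollary~\ref{integrate} yields the asymptotics. Finally, let $\nu\ne0$. By \eqref{aode} and \eqref{aB}, $b\to0$, $|a|$ converges, and $\int^\infty|a|^5dt/t<\infty$. So $a\to0$, and \eqref{U2} shows that $U\to0$ locally uniformly in $z$.
\end{proof}

\section{Necessity and sharpness}\label{s8}

Denote by (ii)$_s$ the statement (ii) of Theorem~\ref{main} with the weight $\jap x^s$. The solution with data $\eps f$, divided by $\eps$, converges in $L^2$ to $e^{-it\cL}f$ as $\eps\to0$. So (ii)$_s$ implies
\begin{equation}\label{lindec}
\|e^{-it\cL}f\|_\infty\les t^{-1/2}\|\jap x^sf\| .
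\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
In view of Lemma~\ref{class} and Theorems~\ref{thmAB} and~\ref{thmC}, it remains to show that (ii) implies (i). By \eqref{lindec}, $|\jap{e^{-it\cL}f,f}|\les_f|t|^{-1/2}$ for $f\in C_c^\infty$. So $\cL$ has no eigenvalues, and hence $\cL\ge0$. Integrating against $Ee^{-E|t|}$ shows that the spectral measure of $f$ gives mass $O(E^{1/2})$ to $[0,E]$. Therefore $\jap{(\cL+D^{-2})^{-1}f,f}\les_fD$ for $D\ge1$.

Let $\varphi$ be a real solution of $\cL\varphi=0$ that tends to zero at both ends, and let $\varphi_D=\chi(x/D)\varphi$. Then $\jap{\cL\varphi_D,\varphi_D}=D^{-2}\|\chi'(x/D)\varphi\|^2$. By the Cauchy--Schwarz inequality,
\[
|\jap{f,\varphi_D}|^2\les_fD\,\jap{(\cL+D^{-2})\varphi_D,\varphi_D}\les D^{-1}\int_{|x|\le2D}\varphi^2\longrightarrow0 .
\]
Since $f$ is arbitrary, $\varphi=0$.
\end{proof}

\begin{prop}\label{sharp}
{\rm(a)} If $s\le\frac12$, then {\rm(ii)$_s$} fails for every potential in Theorem~\ref{main}, including those with $\gamma=1$.

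{\rm(b)} There is a smooth $V$ with $0\le V\les\jap x^{-2}\log^4(2+|x|)$ for which {\rm(ii)$_s$} fails for every $s$. This $V$ satisfies {\rm(i)}, and $\jap x^\gamma V\in L^1$ for all $\gamma<1$.
\end{prop}
\begin{proof}
(a) Fix $t>0$ and $f\in C_c^\infty$. By Duhamel's formula, the Strichartz estimates and dominated convergence, $(e^{-it\cL}-e^{it\p_x^2})(e^{ikx}f)\to0$ in $L^2$ as $k\to\infty$. By Galilean invariance, \eqref{lindec} then implies the same estimate for $V=0$. Letting $t\to\infty$ gives $|\int f|\les\|\jap x^sf\|$, which is false for $s\le\frac12$.

(b) Let $D_n=4^n$ and $d_n=D_n/n$. Define
\[
V=\sum_{n\ge1}\frac{(x-D_n)^2}{d_n^4}\,\chi\Big(\frac{8(x-D_n)}{D_n}\Big),\qquad f_n=\chi\Big(\frac{16(x-D_n)}{D_n}\Big)e^{-(x-D_n)^2/2d_n^2}.
\]
On the support of $f_n$, the operator $\cL$ is a harmonic oscillator, and the Gaussian is its ground state. So $\|(\cL-d_n^{-2})f_n\|\les e^{-cn^2}\|f_n\|$ for some $c>0$. At $t=e^{cn^2/2}$, for large $n$, this gives $|\jap{e^{-it\cL}f_n,f_n}|\ge\frac12\|f_n\|^2$. But \eqref{lindec} would bound the same quantity by $Ct^{-1/2}D_n^{s+1/2}\|f_n\|^2$, a contradiction. Condition (i) holds because $V\ge0$, so that $|\varphi|$ is convex for every zero energy solution $\varphi$.
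\end{proof}

\end{document}
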